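\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sd}{\mathbb{S}^3}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cmc}{\textsc{cmc}~}
\newcommand{\ia}{{\rm({\it i\/})}}
\newcommand{\ii}{{\rm({\it ii\/})}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Doubly periodic CMC surfaces of genus two]{The Moduli Space of Doubly
Periodic Constant Mean Curvature Surfaces of Genus Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all Alexandrov-embedded \cmc surfaces of genus two in the product
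of a flat torus with a line. Hopf projection of the conjugate cousin identifies
their moduli space with the space of spherical tori with one cone point. Some of
the embedded surfaces have no center of symmetry, while those which can solve the
isoperimetric problem have one and are classified by spherical triangles.
\end{abstract}

\maketitle

Let $T=\R^2/\Lambda$ be a flat torus. We consider closed surfaces of genus two in
$T\times\R$ with nonzero constant mean curvature (\textsc{cmc}), scaled to
equal~$1$. Besides the embedded surfaces we admit the \emph{Alexandrov-embedded}
ones, which bound an immersed solid. The lattice $\Lambda$ may vary, and is taken
to be the one generated by the periods of the surface. Two surfaces are identified
if they differ by a translation and a rotation about a vertical axis. Our problem
is to determine the resulting moduli space~$\M$.

Lawson~\cite{law} found the first two such surfaces, for the square and hexagonal
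lattices. Gro\ss e-Brauckmann~\cite{kgb} placed them in one-parameter families,
and Ritor\'e~\cite{rit} obtained a three-parameter family from harmonic maps.
These surfaces matter for the isoperimetric problem in $T\times\R$: a minimizer
which is not a sphere, a cylinder or a pair of horizontal tori must have genus
two~\cite{rr,ros}. That possibility was excluded for many lattices
in~\cite{hprr}, but recent computations of Heller, Heller and Traizet~\cite{hht}
indicate that it does occur. To our knowledge it has remained open which other
surfaces of genus two exist, and even whether all of them have a center of
symmetry. The complete classifications of Gro\ss e-Brauckmann, Kusner and
Sullivan~\cite{gks,gks2} concern genus zero. In higher genus a period problem
intervenes, and their method has not been carried over
(compare~\cite{gkkrs}).

Our main result (Theorem~\ref{thmain}) is that \emph{$\M$ is homeomorphic to the
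space of spherical tori with one cone point}. Each surface meets its horizontal
mirror plane in a single closed curve, and if this curve has length~$L$ then the
cone angle is $2\pi+2L$. No further symmetry is assumed. The tori in question are
well understood~\cite{clw,emp}. It follows that for $L\notin2\pi\Z$ the surfaces
are described by spherical triangles and have a center of symmetry
(Corollary~\ref{cotri}). This covers all isoperimetric surfaces of genus two
(Corollary~\ref{coiso}). For $L=2\pi$, however, we find embedded surfaces with no
center of symmetry (Theorem~\ref{thasym}).

We start from an idea of Gro\ss e-Brauckmann and Kusner~\cite{gk}, which builds
on~\cite{law,kar}. They read off a symmetric \cmc surface from the Hopf circles
bounding its cousin in~$\sd$, and use balancing to deal with the periods. They
obtain necessary conditions for surfaces with few ends, and in passing for doubly
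periodic ones of rectangular symmetry. The step from boundary circles to a
spherical metric, and the use of the maximum principle for uniqueness, are
from~\cite{gks}. We add two things. First, we recover the surface from the metric
by solving a Dirichlet problem whose boundary is just the cone point. Second, we
show that the force form of the solution has a nonnegative Jacobian, and that on a
torus this closes all the periods.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}

\subsection{Alexandrov reflection}

We identify $\R^3$ with the imaginary quaternions and call $\kk$ vertical. A
\emph{horizontal motion} is a horizontal translation or a rotation about a vertical
axis. For a \cmc immersion $f=(x,y,z)$ let $g$ be the induced metric and $\nu$ the
unit normal opposite to the mean curvature vector. We orient by~$\nu$ and write $*$
for the Hodge star. The shape operator $A=d\nu$ has eigenvalues $1\pm\mu$ with
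$\mu\ge0$. With $n=\langle\nu,\kk\rangle$ we have the standard formulas
\begin{equation}\label{glbasic}
\begin{gathered}
 \Delta f=-2\nu,\qquad \nabla n=A\nabla z,\qquad \Delta n=-2(1+\mu^2)\,n,\\
 \Delta\log\mu=2(1-\mu^2)\quad\text{where }\mu>0 .
\end{gathered}
\end{equation}

A closed connected \cmc surface $M$ in $T\times\R$ is Alexandrov-embedded if it
bounds an immersed compact three-manifold, out of which $\nu$ points. Reflection in
horizontal tori gives the following~\cite{ale,kks,rr}.

\begin{theorem}\label{thale}
After a vertical translation such a surface is symmetric under $z\mapsto-z$. It is
the double of a connected surface $M^+$ which has $n>0$ in its interior and $z=n=0$
on its boundary.
\end{theorem}

We need to allow halves whose periods are not yet closed. By a \emph{half-surface}
we mean a compact connected oriented surface $N$ with nonempty boundary, together
with a \cmc immersion $f$ of its universal cover, such that
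\begin{itemize}
\item the deck transformations act on $f$ by horizontal motions, the
\emph{holonomy};
\item $n>0$ in the interior, and $z=n=0$ on~$\partial N$.
\end{itemize}
The metric $g$ and the functions $z,n,\mu$ descend to~$N$. By~\eqref{glbasic} both
$z$ and $n$ are superharmonic, so $z>0$ in the interior. The boundary consists of
geodesic curvature lines. Let $\kappa$ be the principal curvature along~$\partial N$,
which is also the curvature of the plane curve $f(\partial N)$, and let
$\kappa_\perp=2-\kappa$ be the other one. If $t$ denotes the distance
to~$\partial N$, then
\begin{equation}\label{glbdy}
 z=t+O(t^2),\qquad n=\kappa_\perp t+O(t^2),
\end{equation}
and $\kappa_\perp>0$ by Hopf's lemma.

\subsection{Cousins and Hopf projection}

We use Lawson's correspondence~\cite{law} in the first-order form
of~\cite[Thm.~1.1]{gks}, rewritten for our orientation.

\begin{theorem}\label{thlaw}
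A simply connected \cmc surface $f$ has an isometric minimal cousin $q$ in the unit
quaternions~$\sd$, unique up to left translation, with $\bar q\,dq=*df$.
\end{theorem}

Let $\omega=\bar q\,dq$ have components $\omega_1,\omega_2,\omega_3$. The Hopf
projection $\Pi(q)=\frac12q\kk\bar q$ maps $\sd$ onto the sphere of
radius~$\frac12$. Its metric pulls back to $\omega_1^2+\omega_2^2$, and we orient it
so that its area form pulls back to $\omega_1\wedge\omega_2$. We have
\begin{equation}\label{glmc}
 d\omega=-\omega\wedge\omega,\qquad\text{in particular}\qquad
 d\omega_3=-2\,\omega_1\wedge\omega_2 .
\end{equation}

\subsection{Spherical tori}

Accordingly, \emph{spherical} will mean of constant curvature~$4$. A \emph{cone
surface} is a closed connected oriented surface with a finite nonempty set~$S$ of
marked points, and a spherical metric which has conical singularities at~$S$. Let
$\T$ be the space of cone surfaces of genus one with one cone point, up to oriented
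isometry. A sequence $X_j$ converges to $X$ if there are oriented homeomorphisms
$X\to X_j$, matching the cone points, whose bi-Lipschitz constants tend to~$1$. We
write the cone angle as $2\pi\theta$. The Gauss--Bonnet formula gives
\begin{equation}\label{glgb}
 4\area(X)=2\pi(\theta-1).
\end{equation}

Take two copies of a spherical triangle, which need not embed in the sphere, and
glue corresponding sides with opposite directions. The result is a torus in~$\T$,
and $\pi\theta$ is the angle sum of the triangle. Exchanging the copies is an
isometry which acts as $-1$ on first homology. A triangle is \emph{balanced} if its
angles satisfy the triangle inequalities. The next theorem is due to Eremenko,
Mondello and Panov~\cite{emp}. We use it only for the two corollaries.

\begin{theorem}\label{themp}
\ia\ If $\theta>1$ is not an odd integer, the tori of angle $2\pi\theta$ form a
connected two-dimensional orbifold, and each is glued from a balanced triangle.\\
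\ii\ If $\theta=2m+1$, they form a three-dimensional orbifold with
$\lceil m(m+1)/6\rceil$ components.
\end{theorem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The spherical metric of a half-surface}

\subsection{The height function}

Where $n>0$ the cousin is transverse to the Hopf circles, so it projects to a
spherical metric~$h$. The height $z$ satisfies an equation which involves
$h$ alone. We write $D$ and $\dv$ for the gradient and divergence of~$h$. The lemma
combines Theorem~\ref{thlaw} with the duality between minimal and spacelike graphs
(see~\cite{lee}).

\begin{lemma}\label{ledict}
\ia\ If $f$ is a simply connected \cmc surface with $n>0$, then $P=\Pi\circ q$ is an
oriented local isometry for the metric $h=n^2g+dz^2$. The height satisfies
$|Dz|<1$ and
\begin{gather}
 \dv\frac{Dz}{\sqrt{1-|Dz|^2}}=-2, \label{gleq}\\
 n=\sqrt{1-|Dz|^2},\qquad g=n^{-2}(h-dz^2). \label{glrec}
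\end{gather}
Moreover $|\Delta P|\le4|\nabla P|^2$, with derivatives taken in the metric~$g$.\\
\ii\ Conversely, each solution of~\eqref{gleq} with $|Dz|<1$ on a simply connected
oriented spherical surface arises in this way, from an immersion which is unique up
to a horizontal motion.
\end{lemma}

\begin{proof}
\ia\ Since $\omega=*df$, the map $P$ induces the metric $g-(*dz)^2$. This equals~$h$,
because $dz^2+(*dz)^2=(1-n^2)g$. Also $\omega_1\wedge\omega_2=dx\wedge dy=n\,dA_g$.
Take a $g$-orthonormal frame $e_1,e_2$ with $dz(e_2)=0$. It is $h$-orthogonal, with
lengths $1$ and~$n$. This gives \eqref{glrec} and
\begin{equation}\label{glstar}
 dA_h=n\,dA_g,\qquad *dz=n^{-1}*_hdz .
\end{equation}
Thus \eqref{gleq} is the equation $\Delta z=-2n$. Finally $\Delta q=-2q$ gives
$|\Delta P|\le4$, whereas $|\nabla P|^2=1+n^2$.

\ii\ Define $n$ and $g$ by~\eqref{glrec}, and set $\beta=n^{-1}*_hdz$. The same
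frame shows that $g=h+\beta^2$ and that \eqref{glstar} holds. Equation~\eqref{gleq}
says that $d\beta=-2\,dA_h$. Let $q_0$ be a lift to $\sd$ of an oriented developing
map. By~\eqref{glmc}, $\beta$ differs from the third component of $\bar q_0\,dq_0$
by an exact form~$du$. Then $q=q_0e^{u\kk}$ has $\omega_3=\beta$, so $q$ induces the
metric~$g$.

The form $d{*\omega}$ represents the mean curvature vector of~$q$, left translated
to~$1$, and so is orthogonal to the image plane of~$\omega$. Its $\kk$-component is
$d{*\beta}=-ddz=0$. The image plane does not contain~$\kk$, since
$\omega_1\wedge\omega_2\neq0$. Hence $d{*\omega}=0$, and we can solve $df=-*\omega$
with third coordinate~$z$. Then $f$ induces~$g$, and
\[
 \Delta f\,dA_g=d\omega=-\omega\wedge\omega=-2\nu\,dA_g .
\]
So $f$ is \textsc{cmc}, with $dx\wedge dy=dA_h>0$. It is unique up to a horizontal
motion, because $dx^2+dy^2=g-dz^2$ is prescribed.
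\end{proof}

\subsection{Cone points}

The cousin of a boundary curve of $N$ runs along a Hopf circle, and so it projects
to a point.

\begin{lemma}\label{lecone}
The completion of the interior of a half-surface~$N$ with respect to $h$ is a cone
surface~$X(N)$. It has one cone point for each boundary curve~$\gamma$, with angle
$\int_\gamma\kappa_\perp\,ds$. Its area is half the length of~$\partial N$.
\end{lemma}

\begin{proof}
Use Fermi coordinates $(s,t)$ along a lift of~$\gamma$. By~\eqref{glbdy},
\[
 |P_t|=1+O(t),\qquad |P_s|=\kappa_\perp t+O(t^2).
\]
So $P=p_0+tV(s,t)$, where $p_0$ is constant and $V$ is smooth. Here $V(s,0)$ is a unit
tangent vector at~$p_0$, which turns with speed $\kappa_\perp>0$. Therefore polar
coordinates about~$p_0$, with a real-valued angle, pull back to coordinates near
$t=0$. The deck transformation along $\gamma$ preserves the radius and shifts the
angle by $\int_\gamma\kappa_\perp\,ds$. This describes a cone point. The area is
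$\int n\,dA_g=-\frac12\int\Delta z\,dA_g$, which is half the boundary length.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Balancing and the period problem}

\subsection{A curvature bound}

The inequality $z\le n$ is a form of Serrin's height estimate~\cite{ser}. We need a
sharper one, which says that no normal segment has a focal point before it reaches
the mirror plane. It is an analogue of the noncollapsing estimates
in~\cite{bre,al}, and in our situation it follows from an exact identity.

\begin{lemma}\label{lecurv}
Let $N$ be a half-surface with $\chi(N)<0$. Then $n>z$ in the interior,
$\kappa<1$ on the boundary, and $N$ has an interior umbilic. Moreover
\[
 \mu z\le n-z .
\]
\end{lemma}

\begin{proof}
Set $\psi=n-z$. From~\eqref{glbasic} we get
\begin{equation}\label{glpsi}
 \Delta\psi=-2\mu^2n,\qquad |\nabla\psi|=\mu\,|\nabla z| .
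\end{equation}
If $\psi\equiv0$, then $N$ has curvature~$1$ and geodesic boundary, contrary to
$\chi(N)<0$. So $\psi>0$ in the interior, and Hopf's lemma gives
$\partial_t\psi=\kappa_\perp-1>0$ on~$\partial N$. Without umbilics, the direction of
largest curvature would be a line field transverse to~$\partial N$, which forces
$\chi(N)=0$.

On $\partial N$ we have $\mu=\kappa_\perp-1$. So $\rho=\mu z/\psi$ is continuous
on~$N$, with boundary values~$1$. Where $\mu>0$, formulas \eqref{glbasic}
and~\eqref{glpsi} give
\begin{align*}
 \Delta\log\rho
 &=2-2\mu^2-\frac{2n}z-\frac{|\nabla z|^2}{z^2}
   +\frac{2\mu^2n}\psi+\frac{\mu^2|\nabla z|^2}{\psi^2}\\
 &=(\rho^2-1)\Big(\frac{2\psi}z+\frac{|\nabla z|^2}{z^2}\Big),
\end{align*}
using $n=z+\psi$. Hence $\rho$ has no interior maximum greater than~$1$.
\end{proof}

\subsection{Closing the periods}

Consider the $\R^3$-valued form
\[
 \sigma=(n-2z)\,df+z\,d\nu=df\circ B,\qquad B=(n-z)I+z(A-I).
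\]
In a principal frame one checks that $dn\wedge df+dz\wedge d\nu=(\tr A)\,dz\wedge df$.
Since $\tr A=2$, the form $\sigma$ is closed. This is the balancing formula: up to an
exact form and a quarter turn, the horizontal part $(\sigma_1,\sigma_2)$ is the
horizontal force of~\cite{kks}.

The form $\sigma$ vanishes on~$\partial N$, and it transforms by the rotational part
of the holonomy. The eigenvalues of $B$ are $n-z\pm\mu z$. By Lemma~\ref{lecurv} they
are nonnegative, and at an umbilic they are positive. Therefore
\begin{equation}\label{glpos}
 \int_N\sigma_1\wedge\sigma_2=\int_N n\det B\,dA_g>0
 \qquad\text{if }\chi(N)<0 .
\end{equation}

\begin{proposition}\label{prper}
Let $N$ be a half-surface with $\chi(N)<0$.\\
\ia\ If the holonomy consists of translations, then $N$ has positive genus.\\
\ii\ If $N$ is a torus with one hole, then the holonomy consists of translations, and
they form a lattice of rank two.
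\end{proposition}

\begin{proof}
\ia\ Here $\sigma$ descends to~$N$. In genus zero the boundary curves generate the
homology, so $\sigma$ would be exact. Stokes' theorem would then
contradict~\eqref{glpos}.

\ii\ Let $F$ be a primitive of $\sigma_1+i\sigma_2$ on the universal cover. The group
$\pi_1(N)$ acts on $F$ by motions of~$\C$, with the same rotational parts as the
holonomy. The boundary loop is the commutator of the two generators, so it acts by a
translation. It preserves a lifted boundary curve, on which $F$ is constant, and hence
it acts trivially. Thus the generators act by commuting motions.

Suppose one of them is a nontrivial rotation. Then both fix its center, which we may
take to be~$0$. The form $\operatorname{Im}(\bar F\,dF)$ descends to~$N$, vanishes on
$\partial N$, and has differential $2\sigma_1\wedge\sigma_2$. This
contradicts~\eqref{glpos}. So the holonomy is generated by two translations.

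If these are linearly dependent, we may assume that $y$ descends to~$N$. The map
$w=f-(z/n)\,\nu$ takes values in the plane $z=0$, and is smooth up to the boundary
by~\eqref{glbdy}. Its second component $w_2$ descends to~$N$. The function
$nw_2=yn-z\nu_2$ is the Jacobi field of a rotation, and $n$ is a Jacobi field as well,
so $d(n^2*dw_2)=0$. As $n$ vanishes on~$\partial N$, integration by parts shows that
$w_2$ is constant. But at an umbilic the tangential part of $dw$ is $(1-z/n)\,df$,
which has rank two. This is a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Dirichlet problem on a cone surface}

We now reverse the construction of~$X(N)$. The genus plays no role until the last
subsection.

\subsection{Existence and uniqueness}

Equation~\eqref{gleq} prescribes the mean curvature of a spacelike graph. As
in~\cite{bs}, its Dirichlet problem needs no convexity of the boundary, and this lets
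us shrink the boundary to points.

\begin{lemma}\label{leexist}
On a cone surface $X$ there is exactly one continuous function $z$ which vanishes
on~$S$ and is a smooth solution of~\eqref{gleq}, with $|Dz|<1$, on $X\setminus S$. It
satisfies $0<z\le\dist(\cdot,S)$ and $z\le\sqrt{1-|Dz|^2}$ there.
\end{lemma}

\begin{proof}
The difference of two solutions obeys a linear elliptic equation with no term of order
zero. The maximum principle therefore gives a comparison principle, and with it
uniqueness.

For small $\epsilon$ let $X_\epsilon$ be the set where $d:=\dist(\cdot,S)-\epsilon\ge0$.
We first solve
\[
 Qz:=\dv\frac{Dz}{\sqrt{1-|Dz|^2}}=-2\tau\ \text{ on }X_\epsilon,\qquad
 z=0\ \text{ on }\partial X_\epsilon,
\]
by continuity in $\tau\in[0,1]$, starting from $z=0$. The linearization is invertible.
By the usual estimates~\cite[Ch.~13, 17]{gt} it suffices to bound $|Dz|$ away
from~$1$. Let $a$ be the positive definite derivative of the map
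$v\mapsto v/\sqrt{1-|v|^2}$ at~$Dz$. Differentiating the equation gives
\[
 \tfrac12\dv\big(a\,D|Dz|^2\big)
 =\tr\big(a\,(D^2z)^2\big)+\frac{4|Dz|^2}{\sqrt{1-|Dz|^2}}\ge0 .
\]
So the maximum of $|Dz|$ is attained on~$\partial X_\epsilon$.

For the boundary estimate, join a given point of $X_\epsilon$ to $S$ by a shortest
geodesic, and measure distance from the point of this geodesic at distance $\epsilon/2$
from~$S$. This gives a smooth upper support function $\tilde d$ for~$d$, with
$|D\tilde d|=1$ and Laplacian at most $2/\epsilon$. Choose a solution $\xi$ of
$\xi'+2\xi/\epsilon=-3$ which is positive on $[0,\operatorname{diam}X]$. Define $Z$ by
$Z(0)=0$ and $Z'=\xi/\sqrt{1+\xi^2}$. Then $Q(Z\circ\tilde d)\le-3$ at the given point,
so $z-Z\circ d$ has no interior maximum. Hence $0\le z\le Z\circ d$, and
$|Dz|\le Z'(0)<1$ on~$\partial X_\epsilon$.

Let $z_\epsilon$ be the solution for $\tau=1$. By Lemma~\ref{ledict}\ii\ it is locally
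the height of a \cmc surface. So $n_\epsilon-z_\epsilon$ is superharmonic
by~\eqref{glpsi}, and it is positive on~$\partial X_\epsilon$. Thus
$n_\epsilon\ge z_\epsilon$. By comparison, the positive functions $z_\epsilon$ increase
as $\epsilon$ decreases, and they are bounded by $\dist(\cdot,S)$. Hence $n_\epsilon$
stays away from zero on each compact subset of $X\setminus S$. The equation is uniformly
elliptic there, and $z_\epsilon$ converges smoothly to the required solution.
\end{proof}

\subsection{Boundary regularity}

We apply Lemma~\ref{ledict}\ii\ to this solution on the universal cover of
$X\setminus S$. By the uniqueness statement in that lemma, the resulting immersion $f$ is
equivariant under horizontal motions. We must show that each cone point opens up to a
curve of planar reflection.

We use Heinz's gradient estimate~\cite{hei}. There are constants $\delta_0,C_0>0$ with the
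following property. If a vector-valued function on a plane disk of radius~$r$ satisfies
$|\Delta u|\le4|\nabla u|^2$ and $|u|\le\delta_0$, then $|\nabla u|\le C_0\sup|u|/r$ at
the center.

\begin{lemma}\label{lereg}
The immersion $f$ is the interior of a half-surface $N$ with $X(N)=X$.
\end{lemma}

\begin{proof}
Let $E$ be the punctured disk of small radius $\delta\le\min(\delta_0,1/8)$ about a cone
point. The function $z$ is positive and $g$-superharmonic on~$E$, and tends to $0$ at the
cone point. This is impossible at a conformal puncture. So $E$ has oriented conformal
coordinates $(s,t)\in\R/2\pi\Z\times(0,b]$ with $b<\infty$, where $t\to0$ at the cone
point. Write $g=\lambda^2(ds^2+dt^2)$. Derivatives now refer to these coordinates, and we
work on the covering strip. Comparison with a linear function gives
\begin{equation}\label{gllow}
 z\ge ct,\qquad c=b^{-1}\min_{t=b}z>0 .
\end{equation}

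Let $p_0$ be the image of the cone point under the developing map~$P$, and set $u=P-p_0$.
Then $|u|$ is periodic in~$s$, satisfies $0<|u|\le\delta$, and tends to zero as $t\to0$.
The inequality $|\Delta u|\le4|\nabla u|^2$ of Lemma~\ref{ledict} is conformally
invariant. It gives
\[
 \Delta|u|\ge-4|\nabla u|^2,\qquad
 \Delta|u|^2\ge(2-8\delta)|\nabla u|^2\ge|\nabla u|^2 .
\]
So $|u|+4|u|^2$ is subharmonic, and hence $|u|\le2\delta t/b$. Heinz's estimate on disks
of radius $t/2$ now bounds $|\nabla u|$ for $t\le b/2$. Since
$|\nabla u|^2=\lambda^2(1+n^2)$, it also bounds~$\lambda$, so $f$ is Lipschitz.

Thus $u$ and $z$ have bounded Laplacians and zero boundary values, and are $C^{1,\alpha}$
up to $t=0$. There $u_s=0$, and $z_t\ge c$ by~\eqref{gllow}. Conformality and
$h=n^2g+dz^2$ give
\[
 x_t^2+y_t^2=\lambda^2-z_t^2=n^2\lambda^2+z_s^2=|u_s|^2 ,
\]
and this tends to zero as $t\to0$. Extend $f$ to $t<0$, with $x,y$ even and $z$ odd. The
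extension is Lipschitz and $f_t$ is continuous across $t=0$. So it is a weak solution of
$\Delta f=-2f_s\times f_t$, and therefore smooth. It is conformal, and on $t=0$ it has
$\lambda=z_t>0$ and $z=n=0$. Adding the circle $t=0$ at each cone point gives the
half-surface.
\end{proof}

A half-surface is determined by $h$ and~$z$ (Lemma~\ref{ledict}), and $z$ is determined
by~$h$ (Lemma~\ref{leexist}). We have therefore proved:

\begin{theorem}\label{thhalf}
The map $N\mapsto X(N)$ is a bijection from half-surfaces, up to reparametrization and
horizontal motions, to cone surfaces, up to oriented isometry.
\end{theorem}

\subsection{Continuity}

\begin{lemma}\label{lecont}
Let $N_j$ and $N$ be half-surfaces which are tori with one hole. Then $X(N_j)\to X(N)$ if
and only if, after reparametrizations and horizontal motions, $N_j\to N$ smoothly up to
the boundary.
\end{lemma}

\begin{proof}
Suppose $N_j\to N$. Near the boundary $z_j/t$ and $n_j/t$ converge smoothly, and
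by~\eqref{glbdy} $h$ is comparable to $dt^2+t^2ds^2$. So the ratio of $h_j$ to $h$ tends
uniformly to~$1$.

Conversely, suppose the tori converge. In isometric charts away from the cone point the
functions $z_j$ are $1$-Lipschitz. They are locally bounded below by positive constants,
as we see by comparison with the radial solution of~\eqref{gleq} which vanishes on a small
circle. Since $n_j\ge z_j$, subsequences converge smoothly away from the cone point. Each
limit is $z$, by uniqueness.

Now consider the cylinders in the proof of Lemma~\ref{lereg}, for a fixed~$\delta$. Their
lengths $b_j$ are bounded below, because the metrics $g_j$ converge on the annulus between
the radii $\delta/2$ and~$\delta$. They are also bounded above. Indeed, the function
$m(t)=\int z_j(s,t)\,ds$ is at most $2\pi\delta$, while $m'(t)$ is twice the $h_j$-area of
the part of the torus beyond level~$t$, and this area is bounded below. So the constant
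in~\eqref{gllow} and the bound on $\lambda$ are uniform. The reflected maps thus
subconverge smoothly to an immersion on $|t|<\frac12\lim b_j$.

By~\eqref{gllow}, the sets $t\ge b_j/4$ keep a fixed distance from the cone point. So the
two regions of convergence overlap, and the limits fit together to a half-surface with
torus~$X(N)$. By Theorem~\ref{thhalf} this half-surface is~$N$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Surfaces of genus two}

\subsection{The classification}

A sequence converges in $\M$ if, for suitable representatives, the lattices converge and
the immersions converge smoothly.

\begin{theorem}\label{thmain}
The map $M\mapsto X(M^+)$ is a homeomorphism from the moduli space $\M$ of doubly periodic
Alexandrov-embedded \cmc surfaces of genus two onto the space $\T$ of spherical tori with
one cone point. Each $M$ meets its mirror plane in one closed curve~$\gamma$. The length
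$L$ of $\gamma$ and the cone angle $2\pi\theta$ are related by
\[
 L=\pi(\theta-1).
\]
The isometries of the torus correspond to the symmetries of $M$ which preserve~$M^+$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thale}, $M^+$ is a half-surface with $\chi=-1$ whose holonomy consists of
translations. By Proposition~\ref{prper}\ia\ it is not a pair of pants, so it is a torus
with one hole. Thus $X(M^+)\in\T$, and the map is injective by Theorem~\ref{thhalf}. The
formula for $L$ follows from Lemma~\ref{lecone} and~\eqref{glgb}.

Given $X\in\T$, Theorem~\ref{thhalf} provides a half-surface $N$ with $X(N)=X$. By
Proposition~\ref{prper}\ii\ its holonomy is a lattice~$\Lambda$. Schwarz reflection gives
a closed \cmc surface $M$ of genus two in $\R^2/\Lambda\times\R$. Since $\kappa_\perp>0$,
the projection $(x,y)$ has a fold along~$\gamma$, and so it is locally injective on~$N$.
The solid $\{(p,\zeta)\in N\times\R:|\zeta|\le z(p)\}$ is then immersed by
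$(x(p),y(p),\zeta)$, and its boundary is~$M$. So $M\in\M$.

Continuity in both directions is Lemma~\ref{lecont}. Finally, an isometry of $X$ preserves
$z$ by uniqueness. It therefore preserves $g-dz^2$, and extends to a symmetry of~$M$. The
converse is clear.
\end{proof}

The theorem also describes the embedded \cmc surfaces of genus two in flat three-tori. Such
a surface separates, because $\int\nu\,dA=0$. Hence its periods have rank at most two, and
it lifts to some $T\times\R$.

\subsection{The geometry of the family}

\subsubsection{Triangles}

In view of the mirror plane, $M$ has a center of symmetry exactly when it is invariant
under a half-turn about a vertical axis. By Theorem~\ref{thmain} this means that some
isometry of its torus acts as $-1$ on first homology. Theorem~\ref{themp} now gives:

\begin{corollary}\label{cotri}
Every length $L>0$ occurs.\\
\ia\ If $L\notin2\pi\Z$, the surfaces with this $L$ form a connected two-dimensional
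family. Each is determined by a balanced spherical triangle with angle sum $\pi+L$, and has
a center of symmetry.\\
\ii\ If $L=2\pi m$, they form a three-dimensional family with $\lceil m(m+1)/6\rceil$
components.
\end{corollary}

\subsubsection{Isoperimetric surfaces}

\begin{corollary}\label{coiso}
Suppose $M\in\M$ is stable under volume-preserving variations, as is the case when it bounds
an isoperimetric region. Then $L<2\pi$. So $M$ has a center of symmetry, and is the surface
of a balanced triangle with angle sum less than~$3\pi$.
\end{corollary}

\begin{proof}
We recall the area bound of~\cite{rr}. There is a conformal map $M\to\mathbb S^2$ of degree
two, and after a M\"obius transformation its components have mean zero. Using them as test
functions gives $\int|A|^2\le16\pi$. By Gauss--Bonnet, $\int|A|^2=4\area(M)+8\pi$. Hence
\[
 L=2\int_{M^+}n\,dA_g<\area(M)\le2\pi. \qedhere
\]
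\end{proof}

\subsubsection{Embeddedness}

The curve $\gamma$ represents a commutator, so it lifts to a closed plane curve. By
Lemma~\ref{lecone} its total curvature is $\int\kappa\,ds=2L-2\pi\theta=-2\pi$.

\begin{lemma}\label{leemb}
A surface $M\in\M$ is embedded if and only if this plane curve is simple.
\end{lemma}

\begin{proof}
Necessity is clear. If the curve is simple, the sign of its total curvature shows that $M^+$
projects locally to its outer side. Attaching the enclosed disk to $M^+$ gives a local
homeomorphism from a torus to~$T$. It is an isomorphism on fundamental groups, and hence a
homeomorphism. So $M^+$ is a graph over a domain in~$T$.
\end{proof}

\subsubsection{Surfaces with no center of symmetry}

The exceptional lengths in Corollary~\ref{cotri} do give new surfaces, even among the
embedded ones.

\begin{theorem}\label{thasym}
There is a one-parameter family of embedded doubly periodic \cmc surfaces of genus two,
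with $L=2\pi$, which have no center of symmetry.
\end{theorem}

\begin{proof}
Cut the sphere into two caps along the circle of latitude~$\ell$. Divide this circle into
equal arcs $I_j$, $j\in\Z/3$. Attach the arc $I_j$ of the upper cap to the arc $I_{-j}$ of
the lower cap, by a rotation about the polar axis. The six endpoints become one point, and
we obtain a torus $X_\ell\in\T$ with cone angle~$6\pi$. Let $M_\ell$ be the corresponding
surface. It has $L=2\pi$.

The monodromy of $X_\ell$ is the group of order three about the polar axis, so latitude is
a function on~$X_\ell$. An isometry which acts as $-1$ on homology develops to a rotation
which conjugates the monodromy to its inverse. It therefore reverses latitude. Since it
fixes the cone point, $\ell=0$. Thus $M_\ell$ has no center of symmetry for $\ell\ne0$.

By continuity it remains to show that $M_0$ is embedded. The torus $X_0$ is glued from an
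equilateral triangle, so it has a dihedral group of twelve isometries. Hence $\gamma$
consists of twelve congruent arcs of length $\pi/6$, each obtained from the previous one by
reflection in a normal line. Orient $\gamma$ so that its total curvature is $2\pi$. Its
curvature is then $-\kappa$, which exceeds $-1$ by Lemma~\ref{lecurv}.

Place one arc so that it starts on the real axis, with tangent angle $\vartheta(0)=\pi/2$,
and ends on the line $\R e^{i\pi/6}$, with $\vartheta(\pi/6)=2\pi/3$. From $\vartheta'>-1$ we
get
\[
 \pi/3\le\vartheta\le5\pi/6 .
\]
So both $\langle\gamma,i\rangle$ and $\langle\gamma,e^{2\pi i/3}\rangle$ strictly increase
along the arc. The first starts at zero, and the second ends at zero. The arc is therefore
simple, avoids the origin, and has its interior in the open sector $0<\arg<\pi/6$. Its
reflected copies lie in the other eleven sectors. Thus $\gamma$ is simple, and
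Lemma~\ref{leemb} applies.
\end{proof}

The lattice of a surface depends transcendentally on its spherical torus, and we have not
computed it. Nor do we determine exactly which tori give embedded surfaces, or which of the
triangles in Corollary~\ref{coiso} give minimizers.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
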